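\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Real}{\mathrm{Re}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Hypothesis}
\numberwithin{equation}{section}

\title{The Calder\'on problem for geometric Kramers-Fokker-Planck operators on manifolds with boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The albedo operator relates the incoming and outgoing traces of the stationary solutions to the Kramers-Fokker-Planck equation. It is also the law of the exit state of the Langevin process. We prove that, at any one fixed friction and temperature, it determines a smooth compact riemannian manifold with boundary up to isometry. It also determines the force field and, for operators acting on a hermitian bundle, the connection and the matrix potential. No assumption is made about topology, convexity, conjugate points or trapped geodesics. Fast particles with an almost normal incidence suffice. The proof recovers the curvature along each geodesic separately, from a one dimensional inverse problem whose spectral parameter comes from the large deviations of the speed.
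\end{abstract}

\noindent\textbf{MSC2020:} 35R30, 35Q84, 35H10, 53C24, 58J32, 58J65\\
\noindent\textbf{Keywords:} Kramers-Fokker-Planck equation, Langevin process, Calder\'on problem, albedo operator, lens rigidity.

\tableofcontents

\section{Introduction}

\subsection{Motivations}

Boundary value problems for geometric Kramers-Fokker-Planck operators were set up by Nier in \cite{Nie}. That analysis relies on the Calder\'on projector, computed there in dimension one, and on an operator $C^L_\pm(\lambda)$ which maps one half of the trace of a solution to the other half. The lack of information about these objects in higher dimension is pointed out in \cite[Sections 1.4 and 4.4]{Nie}. Traces and boundary regularity are now much better understood (see e.g.\ \cite{LRR}\cite{KiWe}\cite{NiVa}). Here we ask how much of the manifold and of the operator is encoded in the boundary values of the solutions. The answer is that everything is. Several circumstances motivate this question.
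\begin{itemize}
\item For the Langevin process, these boundary values give the position and velocity with which a particle leaves a domain, knowing how it entered. This is all that an outside observer without a clock can record.

\item Bismut's hypoelliptic Laplacian \cite{Bis}\cite{BiLe} interpolates between the Laplacian and the geodesic flow, and each end carries a classical inverse problem. For infinite friction one formally gets the anisotropic Calder\'on problem \cite{Cal}. Its classical uniqueness theorems assume analyticity or dimension two \cite{LaUh}, or a product structure \cite{DKSU}. In dimension two, only the conformal class can be recovered. For zero friction one gets the scattering and lens rigidity problems. They are solved for simple surfaces \cite{PeUh} and under a convex foliation condition \cite{SUV}, and uniqueness fails in general \cite{CrKl}. We shall see that no restriction is left when the friction is positive and finite.

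\item Arbitrary smooth manifolds have been recovered from other kinds of data, such as spectral or wave data \cite{BeKu} and nonlocal equations \cite{FGKU}. The result closest to ours is due to Kurylev, Lassas and Uhlmann \cite{KLU}. In dimension at least three they recover a manifold from its once broken geodesics, which appear as singularities in radiative transfer (see also \cite{ChSt}). Fokker-Planck collisions produce no broken rays: a beam just spreads smoothly \cite{BaPa}. We are not aware of an earlier uniqueness result for the metric in this case.
\end{itemize}

\subsection{The problem}

Let $(\overline Q=Q\sqcup\partial Q,g)$ be a smooth compact connected riemannian manifold of dimension $d\ge2$, with $\partial Q\neq\emptyset$ and outer unit normal $n$. The metric identifies $T^*Q$ with the phase space $X=TQ$, whose points are written $x=(q,p)$. The projection onto the base is $\pi$ and the unit sphere bundle is $SQ$. We set
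$$
\partial X^\pm=\{(q,p):\ q\in\partial Q,\ \pm p\cdot n>0\},\qquad
\partial S^\pm=\partial X^\pm\cap\{|p|=1\}.
$$
The friction $\gamma>0$ and the temperature $h>0$ are fixed once and for all. Let $\mathcal Y$ be the geodesic vector field on $X$ and let $F$ be a smooth real vector field on $\overline Q$. The Langevin process $x_t=(q_t,p_t)$ has the generator
$$
L=\mathcal Y+F\cdot\nabla_p+\gamma\,(h\Delta_p-p\cdot\nabla_p),
$$
and it is stopped at $\tau=\inf\{t>0:\ q_t\notin Q\}$. When $F=-\nabla V$, $\gamma=1$ and $h=\frac12$, conjugation with the square root of the Maxwellian turns $-L$ into the operator $P_{-,Q,g}(V)-\frac d2$ of \cite{Nie}.

As in \cite[Section 8.4]{Nie}, we also allow a smooth hermitian bundle $E\to\overline Q$ of finite positive rank with a unitary connection $\nabla$. Let $c$ be a smooth section of $\mathrm{End}(E)$ with $c+c^*\ge0$. On sections of $\pi^*E$ we consider
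$$
\mathcal L=\nabla_{\mathcal Y}+F\cdot\nabla_p+\gamma\,(h\Delta_p-p\cdot\nabla_p)-c .
$$
A fixed spectral parameter may be included in $c$. The scalar case is $E=\overline Q\times\cz$ with the trivial connection.

The path $t\mapsto q_t$ is $\mathcal C^1$. Let $\Pi_t:E_{q_0}\to E_{q_t}$ be the parallel transport along it, and set $M_t=N_t\Pi_t^{-1}$, where $\dot N_t=-N_t\Pi_t^{-1}c(q_t)\Pi_t$ and $N_0=\Id$. Then $\|M_t\|\le1$. By It\^o's formula,
\begin{equation}\label{eq.ito}
M_tu(x_t)-\int_0^tM_s(\mathcal Lu)(x_s)\,ds
\end{equation}
is a local martingale for every smooth section $u$.

\begin{definition}
The albedo operator is defined for $f\in\mathcal C^\infty_0(\partial X^+;\pi^*E)$, extended by zero to $\partial X$, by
$$
(\mathcal Af)(x)=\mathbb E_x\big[1_{\{\tau<\infty\}}M_\tau f(x_\tau)\big],\qquad x\in\partial X^- .
$$
\end{definition}

This is the Feynman-Kac formula for the trace on $\partial X^-$ of the solution to $\mathcal Lu=0$, $u|_{\partial X^+}=f$ (see \cite[Theorem 2.10]{LRR} for classical solutions of the scalar euclidean evolution problem). The graph of $\mathcal A$ is thus the space of Cauchy data, and $\mathcal A$ is the analogue on $Q$ of $C^L_-(\lambda)$. Only the above definition will be used.

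Consider two sets of data $(\overline Q_i,g_i,F_i,E_i,\nabla^i,c_i)$, $i=1,2$, \emph{with the same boundary}. This means that $\partial Q_1$ and $\partial Q_2$ are identified by an isometry, and that the bundles $E_i$ are unitarily identified over the boundary. The spaces $T_qQ_i=T_q\partial Q\oplus\rz n$, $q\in\partial Q$, are then identified too. Hence $\mathcal A_1$ and $\mathcal A_2$ act between the same spaces.

\begin{assumption}\label{hyp}
There are an open set $\mathcal W\subset\partial S^-$ and $r_0>0$ such that, for every $f\in\mathcal C^\infty_0(\partial X^+;\pi^*E)$,
$$
\mathcal A_1f=\mathcal A_2f\quad\text{a.e.\ on }\ \{(q,p)\in\partial X^-:\ |p|>r_0,\ (q,p/|p|)\in\mathcal W\}.
$$
\end{assumption}

\subsection{Main results}

\begin{theorem}\label{th.main}
Assume Hypothesis~\ref{hyp} with a set $\mathcal W$ which contains the inner normal vectors $(q,-n(q))$, $q\in\partial Q$. This holds in particular when $\mathcal A_1=\mathcal A_2$. Then there exist an isometry $\Psi:(\overline Q_1,g_1)\to(\overline Q_2,g_2)$ and a unitary isomorphism $G:E_1\to\Psi^*E_2$, both equal to the identity over the boundary, such that
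$$
\Psi_*F_1=F_2,\qquad G\nabla^1=(\Psi^*\nabla^2)G,\qquad Gc_1=(\Psi^*c_2)G .
$$
\end{theorem}

Conversely, such a pair $(\Psi,G)$ leaves $\mathcal A$ unchanged. So the albedo operator is a complete invariant.

The main step involves only one geodesic. A \emph{chord} is a unit speed geodesic $\sigma:[0,\ell]\to\overline Q$ with $\sigma((0,\ell))\subset Q$, $\dot\sigma(0)\in\partial S^-$ and $\dot\sigma(\ell)\in\partial S^+$. It may have conjugate points and self-intersections. In a parallel orthonormal frame of $\dot\sigma^\perp$, the normal Jacobi fields solve $y''+R(s)y=0$, where the curvature $R(s)$ is a real symmetric matrix of size $d-1$.

\begin{theorem}\label{th.chord}
Assume Hypothesis~\ref{hyp}. Let $\xi^-\in\mathcal W$ be the initial vector of a chord $\sigma_1$ in $Q_1$ and of a chord $\sigma_2$ in $Q_2$. Take parallel orthonormal frames along them which coincide at $s=0$. Then the two chords have the same length $\ell$ and the same final vector, and
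$$
R_1(s)=R_2(s)\qquad\text{for all } s\in[0,\ell].
$$
Moreover, any variation of $\xi^-$ in $\partial S^-$ induces Jacobi fields along $\sigma_1$ and $\sigma_2$ with the same components in these frames.
\end{theorem}

\subsection{Guidelines for reading this text}

A fast particle follows a chord with a probability close to one, and this only reveals the scattering relation. We look instead at the exponentially rare particles which leave the domain noticeably slower or faster than they entered. Some of them still follow the chord, with a speed such that $|p|^{3/2}$ is proportional to $|s-z|$. Here $s$ is the arclength and $z$ is a virtual stopping point outside $[0,\ell]$. Their transverse variations are governed by the equation
\begin{equation}\label{eq.model}
j''+R(s)\,j+\frac{2}{9\,(s-z)^2}\,j=0 .
\end{equation}
The albedo operator gives the transfer matrix of \eqref{eq.model} for large $z$. After analytic continuation, $z$ can be moved to any point of the chord.

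\begin{itemize}
\item Section~\ref{se.model} solves the inverse problem for \eqref{eq.model}. It adapts the method of spectral mappings of Sturm-Liouville theory \cite{FrYu}\cite{Ben}.
\item Section~\ref{se.wkb} gives the high velocity asymptotics of $\mathcal A$. It is a WKB construction of a standard kind for small noise problems (see \cite{FlSo}). The characteristics are riemannian cubics \cite{NHP}, that is, extremals of the squared acceleration. This action is familiar for the hypoelliptic Laplacian \cite{Bis}\cite{Leb}.
\item Section~\ref{se.chord} derives \eqref{eq.model} and proves Theorem~\ref{th.chord}. Pointwise recovery along one geodesic also occurs, by other means and for a known metric, in \cite{FeOk}.
\item Section~\ref{se.global} proves Theorem~\ref{th.main}. Local isometries are obtained from Jacobi fields as in Cartan's theorem (see \cite{ChEb}, and \cite{HHILU} for an inverse problem of this type). They are then glued across the cut locus of the boundary.
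\item Section~\ref{se.appli} contains an application to closed manifolds and some comments.
\end{itemize}

\section{One dimensional model problem}\label{se.model}

\subsection{Presentation}

Let $R$ be a continuous function on $[0,\ell]$ with values in the real symmetric matrices of size $m$, and let $\hat\cz=\cz\cup\{\infty\}$. For $z\in\hat\cz\setminus[0,s]$, the transfer matrix $T_R(s,z)$ of \eqref{eq.model} maps $(j(0),j'(0))$ to $(j(s),j'(s))$. It is holomorphic in $z$, including at $z=\infty$, where \eqref{eq.model} is the Jacobi equation. It is also symplectic:
\begin{equation}\label{eq.sympl}
T_R=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad
T_R^{-1}=\begin{pmatrix}D^T&-B^T\\-C^T&A^T\end{pmatrix}.
\end{equation}

\subsection{Results}

\begin{proposition}\label{pr.nonlin}
Let $N^\pm$ be two constant matrices, with $N^-(0,y)=(0,y)$ for all $y\in\rz^m$. Assume that
$$
T_{R_1}(\ell,z)\,N^-=N^+\,T_{R_2}(\ell,z)
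$$
for all real $z$ with $|z|$ large enough. Then $R_1=R_2$ and $N^\pm=\Id$.
\end{proposition}

\begin{proposition}\label{pr.lin}
Let $k\in\mathcal C^0([0,\ell];\cz^m)$. Assume that
$$
\int_0^\ell(s-z)^{-2}\,k(s)\cdot j(s)\,ds=0
$$
for all real $z$ with $|z|$ large enough and all solutions $j$ to \eqref{eq.model}. Then $k=0$.
\end{proposition}

\subsection{Estimate near the singular point}

\begin{lemma}\label{le.sing}
Fix $s\in(0,\ell)$. There exists $C>0$ such that, when $\Real z\ge s$ and $0<|z-s|\le1$, any solution on $[0,s]$ to
\begin{equation}\label{eq.inhom}
j''(t)+R(t)j(t)+\frac{2}{9(t-z)^2}\,j(t)=\frac{k(t)}{(t-z)^2}
\end{equation}
satisfies
$$
|j(s)|\le C|z-s|^{1/3}\big(|j(0)|+|j'(0)|\big)+C\|k\|_{L^\infty}.
$$
The same estimate holds for solutions on $[s,\ell]$ when $\Real z\le s$, with the Cauchy data taken at $\ell$.
\end{lemma}

\begin{proof}
Set $a(t)=z-t$. It has a nonnegative real part and we use principal powers. On $[0,s]$ the function $|a|$ decreases and $2|a(t)|\ge|z-s|+s-t$. When $R=0$ and $k=0$, the solutions are combinations of $a^{1/3}$ and $a^{2/3}$. The corresponding Green kernel is
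$$
K(t,t')=3\big(a(t)^{1/3}a(t')^{2/3}-a(t)^{2/3}a(t')^{1/3}\big),
$$
and $|K(t,t')|\le6|a(t)|^{1/3}|a(t')|^{2/3}$ for $t'\le t$. Since $s\le|a(0)|\le s+1$, Duhamel's formula shows that $u(t)=|a(t)|^{-1/3}|j(t)|$ satisfies
$$
u(t)\le C\big(|j(0)|+|j'(0)|\big)+C\int_0^tu(t')\,dt'+6\|k\|_{L^\infty}\int_0^s|a(t')|^{-4/3}dt' .
$$
The last integral is at most $C|z-s|^{-1/3}$, and Gronwall's lemma gives the result. The second statement follows by the reflection $t\mapsto\ell-t$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Proposition~\ref{pr.nonlin}]
Write $T_i=T_{R_i}$. By analyticity the assumption holds for all $z\in\hat\cz\setminus[0,\ell]$. Let $\tilde T_i(s,z)$ be the transfer matrix from $\ell$ to $s$, which is holomorphic for $z\notin[s,\ell]$. For $z\notin[0,\ell]$ we get
$$
P(s,z):=T_1(s,z)\,N^-\,T_2(s,z)^{-1}=\tilde T_1(s,z)\,N^+\,\tilde T_2(s,z)^{-1}.
$$
Fix $s\in(0,\ell)$. The two expressions together extend $P(s,\cdot)$ holomorphically to $\hat\cz\setminus\{s\}$. By \eqref{eq.sympl}, its upper right block is
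$$
P_{12}=\begin{pmatrix}A_1&B_1\end{pmatrix}N^-\begin{pmatrix}-B_2^T\\A_2^T\end{pmatrix}.
$$
The columns of $A_i$ and $B_i$ are values at $s$ of solutions with fixed Cauchy data at $0$. Lemma~\ref{le.sing} with $k=0$ gives $P_{12}=O(|z-s|^{2/3})$ as $z\to s$ with $\Real z\ge s$. The second expression gives the same bound for $\Real z\le s$. So $P_{12}(s,\cdot)$ is holomorphic on $\hat\cz$ and vanishes at $z=s$. It is therefore identically zero.

Now fix $z\notin[0,\ell]$ and set $U_i=R_i+\frac29(s-z)^{-2}$. Then
$$
\partial_sP=\begin{pmatrix}0&\Id\\-U_1&0\end{pmatrix}P-P\begin{pmatrix}0&\Id\\-U_2&0\end{pmatrix}.
$$
Since $P_{12}=0$, this reads
$$
P_{11}=P_{22},\qquad \partial_sP_{11}=P_{21}=-\partial_sP_{22},\qquad \partial_sP_{21}=P_{22}U_2-U_1P_{11}.
$$
Hence $P_{21}=0$, and $P_{11}=P_{22}$ does not depend on $s$. At $s=0$ we have $P=N^-$, whose lower right block is $\Id$. Thus $P=\Id$ for all $s$, which gives $N^\pm=\Id$ and $U_1=U_2$.
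\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.lin}]
Let $u(\cdot,z)$ solve \eqref{eq.inhom} with zero Cauchy data at $0$. By Green's formula and the assumption, its Cauchy data at $\ell$ vanish for large real $z$, hence for all $z\notin[0,\ell]$. So $u$ is also the solution with zero data at $\ell$. As above, $u(s,\cdot)$ extends holomorphically to $\hat\cz\setminus\{s\}$ for $s\in(0,\ell)$. It is bounded near $z=s$ by Lemma~\ref{le.sing}, and it vanishes at $z=\infty$. Hence $u=0$ and $k=0$.
\end{proof}

\section{High velocity asymptotics of the albedo operator}\label{se.wkb}

\subsection{Chords}

Embed $(\overline Q,g)$ in a closed riemannian manifold of the same dimension, with geodesic flow $\varphi^s$. For $\xi\in\partial S^-$, let $\ell(\xi)\in(0,+\infty]$ be the first positive time at which $\pi\varphi^s\xi\in\partial Q$. The function $\ell$ is lower semicontinuous. The following fact is classical.

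\begin{lemma}\label{le.chords}
The initial vectors of the chords form an open dense subset $\mathcal G$ of $\partial S^-$.
\end{lemma}

\begin{proof}
The set is open by transversality. The map $(\xi,s)\mapsto\varphi^s\xi$ is injective on $\{0<s<\ell(\xi)\}$. It carries $|\xi\cdot n|\,d\xi\,ds$ to the Liouville measure, which is finite. Hence $\ell<\infty$ almost everywhere. The unit vectors tangent to $\partial Q$ form a submanifold of codimension two, so their orbits fill a null set. Thus $\mathcal G$ has full measure.
\end{proof}

\subsection{WKB solutions}

For small $\varepsilon>0$ we use the velocity $v=\varepsilon p$ and the process $x^\varepsilon_t=(q_{\varepsilon t},\varepsilon p_{\varepsilon t})$. Its generator is
$$
L_\varepsilon=\mathcal Y-\varepsilon\gamma\,v\cdot\nabla_v+\varepsilon^2F\cdot\nabla_v+\nu\Delta_v,\qquad \nu=\gamma h\varepsilon^3 .
$$
The operator $\mathcal L_\varepsilon$ is obtained from $L_\varepsilon$ by replacing $\mathcal Y$ with $\nabla_{\mathcal Y}-\varepsilon c$. For a real function $\Phi$,
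\begin{equation}\label{eq.conj}
\nu e^{-\Phi/\nu}L_\varepsilon e^{\Phi/\nu}
=\mathcal H(d\Phi)-\varepsilon\gamma\,v\cdot\nabla_v\Phi+\varepsilon^2F\cdot\nabla_v\Phi+\gamma h\varepsilon^3\Delta_v\Phi ,
\end{equation}
where the hamiltonian $\mathcal H$ on $T^*X$ is given by
$$
\mathcal H(d\Phi)=\mathcal Y\Phi+|\nabla_v\Phi|^2 .
$$
Along $\partial X^\pm$, it is an affine function of the conormal component of the covector, with a nonzero coefficient. Hence every covector of $\partial X^\pm$ has exactly one lift to $\{\mathcal H=0\}$. We use this identification without further mention.

Fix a chord $\sigma$, with initial and final vectors $\xi^-$ and $\xi^+$. Take a small coordinate ball $\Sigma\subset\partial X^+$ centered at $\xi^+$. The orbits of $\mathcal Y$ which join $\partial X^-$ to $\Sigma$ fill an embedded flow box. Let $\phi\in\mathcal C^\infty_0(\partial X^+;\rz)$ satisfy
\begin{equation}\label{eq.small}
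\sup|\phi|+\|\phi\|_{\mathcal C^2(\Sigma)}<\delta .
\end{equation}
For small $\delta$, the null bicharacteristics of $\mathcal H$ which end at the points $(y,d\phi(y))$, $y\in\Sigma$, project onto a family of curves $\mathcal C^1$-close to this flow box. These curves, called characteristics, therefore foliate a set which contains a fixed smaller flow box $U$ around $\dot\sigma([0,\ell])$. On this set the method of characteristics gives a smooth solution to
$$
\mathcal H(d\Phi_0)=0,\qquad\Phi_0=\phi\ \text{ on }\Sigma,\qquad|\Phi_0|\le C\delta .
$$
The characteristics are the integral curves of
$$
Z=\mathcal Y+2\nabla_v\Phi_0\cdot\nabla_v .
$$
With the convention $\Phi_k=0$ for $k<0$, define $\Phi_1,\dots,\Phi_4$ by $\Phi_k|_\Sigma=0$ and
\begin{equation}\label{eq.phase}
\begin{split}
Z\Phi_k={}&-\sum_{0<m<k}\nabla_v\Phi_m\cdot\nabla_v\Phi_{k-m}+\gamma\,v\cdot\nabla_v\Phi_{k-1}\\
&-F\cdot\nabla_v\Phi_{k-2}-\gamma h\Delta_v\Phi_{k-3}.
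\end{split}
\end{equation}
For $b\in\mathcal C^\infty_0(\partial X^+;\pi^*E)$, define the amplitudes by $b_0|_\Sigma=b$, $b_1|_\Sigma=0$ and
\begin{equation}\label{eq.ampl}
\nabla_Zb_0=0,\qquad \nabla_Zb_1=c\,b_0-(2\nabla_v\Phi_1-\gamma v)\cdot\nabla_vb_0 .
\end{equation}
Set $\Phi^\varepsilon=\sum_{k=0}^4\varepsilon^k\Phi_k$ and $u_\varepsilon=e^{\Phi^\varepsilon/\nu}(b_0+\varepsilon b_1)$. The right-hand side of \eqref{eq.conj} is $O(\varepsilon^5)$ for $\Phi=\Phi^\varepsilon$. Together with \eqref{eq.ampl} this gives, uniformly on $U$,
\begin{equation}\label{eq.resid}
\big|L_\varepsilon e^{\Phi^\varepsilon/\nu}\big|+|\mathcal L_\varepsilon u_\varepsilon|\le C_{\phi,b}\,\varepsilon^2e^{\Phi^\varepsilon/\nu}.
\end{equation}

\begin{proposition}\label{pr.wkb}
There exist $\delta>0$ and a neighborhood $U^-$ of $\xi^-$ in $\partial X^-$ with the following property. Let $\phi$ satisfy \eqref{eq.small} and set $f_\varepsilon(q,p)=(e^{\phi/\nu}b)(q,\varepsilon p)$. Then, as $\varepsilon\to0$,
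$$
(\mathcal Af_\varepsilon)(q,v/\varepsilon)=e^{\Phi^\varepsilon(q,v)/\nu}\Big(b_0(q,v)+\varepsilon b_1(q,v)+O(\varepsilon^2)\Big)
$$
uniformly with respect to $(q,v)\in U^-$.
\end{proposition}

\begin{proof}
Start $x^\varepsilon$ at $x\in U^-$. Let $T$ be the minimum of $\ell+1$ and of the first positive time at which it reaches the boundary of $U$. Call $\mathcal B$ the event $\{x^\varepsilon_T\notin\Sigma\}$.

\noindent\textbf{a)} Take coordinates on $U$ in which $\mathcal Y$ is a constant vector field. Up to time $T$, the process $x^\varepsilon_t-x-t\mathcal Y$ is the sum of a drift $O(\varepsilon)$ and of a martingale with quadratic variation at most $C\nu$. The process cannot leave $U$ through $\partial X^-$, because the velocity points inward near this face. Choose $U^-$ small enough. Then, for small $\varepsilon$, the event $\mathcal B$ requires that the martingale exceed a fixed positive size. The exponential martingale inequality gives
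$$
\mathbb P_x(\mathcal B)\le Ce^{-\kappa/\nu},
$$
where $\kappa>0$ does not depend on $\phi$ or $\delta$.

\noindent\textbf{b)} By \eqref{eq.resid} and Gronwall's lemma, $\mathbb E_x\big[e^{\Phi^\varepsilon(x^\varepsilon_{t\wedge T})/\nu}\big]\le Ce^{\Phi^\varepsilon(x)/\nu}$. Let $M^\varepsilon_t=M_{\varepsilon t}$. Then \eqref{eq.ito}, the bound $\|M_t^\varepsilon\|\le1$ and \eqref{eq.resid} yield
$$
\mathbb E_x\big[M^\varepsilon_Tu_\varepsilon(x^\varepsilon_T)\big]=u_\varepsilon(x)+O(\varepsilon^2)\,e^{\Phi^\varepsilon(x)/\nu}.
$$
Outside $\mathcal B$ we have $\tau=\varepsilon T$ and $u_\varepsilon(x_T^\varepsilon)=f_\varepsilon(x_\tau)$. Moreover $|\phi|<\delta$ everywhere and $|\Phi^\varepsilon|\le C\delta+O(\varepsilon)$ on $U$. Hence the left-hand side differs from $(\mathcal Af_\varepsilon)(q,v/\varepsilon)$ by at most
$$
C_b\,e^{(2C\delta-\kappa+O(\varepsilon))/\nu}\,e^{\Phi^\varepsilon(x)/\nu}.
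$$
It suffices to take $2C\delta<\kappa$.
\end{proof}

\subsection{Comparison of two operators}

The objects attached to the two sets of data carry an index $i$ or $(i)$. The set $\mathcal W'=\mathcal W\cap\mathcal G_1\cap\mathcal G_2$ is open and dense in $\mathcal W$, by Lemma~\ref{le.chords}.

\begin{proposition}\label{pr.compare}
Assume Hypothesis~\ref{hyp} and let $\xi^-\in\mathcal W'$. Then the following properties hold for $\delta$ and $U^-$ small enough.
\begin{description}
\item[a)] The two chords have the same final vector $\xi^+$.
\item[b)] For $\phi$ satisfying \eqref{eq.small}, $\Phi_k^{(1)}=\Phi_k^{(2)}$ on $U^-$ for $k=0,1,2$. When the two manifolds, metrics and forces coincide, we also have $b_k^{(1)}=b_k^{(2)}$ on $U^-$ for $k=0,1$.
\item[c)] For every small enough $\mu^+\in T^*_{\xi^+}\partial X^+$, the null bicharacteristics of $\mathcal H_1$ and $\mathcal H_2$ which end at $(\xi^+,\mu^+)$ start from the same point of $T^*\partial X^-$.
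\end{description}
\end{proposition}

\begin{proof}
The terms of the expansion of Proposition~\ref{pr.wkb} are continuous and its remainder is uniform. So the equality almost everywhere of Hypothesis~\ref{hyp} is enough to compare the two expansions at every point of $U^-$.

\noindent\textbf{a)} Take $\phi=0$, so that $\Phi^\varepsilon=0$. Since the connections are unitary, the leading terms give $|b(\xi_1^+)|=|b(\xi_2^+)|$ for all $b$. Hence $\xi_1^+=\xi_2^+$.

\noindent\textbf{b)} Choose $b$ without zeros on $\overline\Sigma$. Comparing the norms shows that the two phases differ by $O(\nu)=O(\varepsilon^3)$ on $U^-$. This is the first statement. When $g$ and $F$ are the same, the phases $\Phi^\varepsilon$ are identical and the amplitudes can be compared for any $b$.

\noindent\textbf{c)} Choose $\phi$ satisfying \eqref{eq.small} with $d\phi(\xi^+)=\mu^+$. Replace $\phi$ by $\phi+t\psi$ and differentiate at $t=0$. The derivative of $\Phi_0^{(i)}$ is annihilated by $Z_i$. Its value at $x\in U^-$ is therefore $\psi(y_i(x))$, where $y_i(x)\in\Sigma$ is the endpoint of the characteristic issued from $x$. Since $\psi$ is arbitrary, b) gives $y_1=y_2$ on $U^-$.

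For small $\mu^+$ there is $x\in U^-$ with $y_1(x)=\xi^+$. Both bicharacteristics then start over this point $x$. Their initial covector is the differential at $x$ of the common function $\Phi_0|_{U^-}$.
\end{proof}

\section{Analysis along one chord}\label{se.chord}

\subsection{Polar coordinates}

We recall standard facts about $SQ$ (see \cite[Chapter 1]{Pat}). Let $\mathcal X$ be the geodesic vector field of $SQ$ and let $\alpha$ be the contact form, $\alpha_\xi=\langle\xi,d\pi\,\cdot\,\rangle$. They satisfy $\alpha(\mathcal X)=1$ and $\mathbf i_{\mathcal X}d\alpha=0$, and $\alpha$ vanishes on vertical vectors. The horizontal and vertical components identify $\ker\alpha_\xi$ with $\xi^\perp\oplus\xi^\perp$, and
$$
d\alpha\big((j,k),(\tilde j,\tilde k)\big)=k\cdot\tilde j-j\cdot\tilde k .
$$
Along a chord and in a parallel frame, the Lie derivative of a section $\zeta=(j,k)$ of $\ker\alpha$ is
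\begin{equation}\label{eq.lie}
\mathrm{Lie}_{\mathcal X}\zeta=(j'-k,\ k'+Rj).
\end{equation}
The pull-back of $\alpha$ to $\partial S^\pm$ depends only on the metric of $\partial Q$.

Write $v=\rho\,\xi$ with $\xi\in SQ$, and set $w=\rho^{3/2}$. A covector on $X\setminus\{v=0\}$ is written $\beta\,dw+\varpi$ with $\varpi\in T^*SQ$. Let $a:T^*SQ\to TSQ$ map a covector to the vertical vector which is dual to its restriction to the unit sphere. It is symmetric and $a\alpha=0$. Since $\mathcal Y=\rho\mathcal X$ and $\partial_\rho=\frac32\rho^{1/2}\partial_w$, we get
$$
\rho^{-1}\mathcal H=\varpi(\mathcal X)+\tfrac94\beta^2+w^{-2}\varpi(a\varpi).
$$
The null bicharacteristics of $\mathcal H$ are those of $\rho^{-1}\mathcal H$. The parameter $s$ of the latter is the arclength, and $Z=\rho\,\frac d{ds}$ along a characteristic. We now replace $\varpi$ by
$$
\eta=\varpi+\tfrac94\beta^2\alpha .
$$

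\begin{lemma}\label{le.hamil}
Set $W=2w^{-2}a\eta$. In local coordinates on $SQ$, the null bicharacteristics satisfy $\eta(\mathcal X)=-w^{-2}\eta(a\eta)$ and
\begin{align*}
w'&=\tfrac92\beta, & \beta'&=2w^{-3}\eta(a\eta),\\
\xi'&=\mathcal X+W, & \eta'&=-(D\mathcal X)^T\eta+\tfrac94\beta^2\,\mathbf i_Wd\alpha+O(|\eta|^2).
\end{align*}
\end{lemma}

\begin{proof}
Since $a\varpi=a\eta$, only the last equation needs a computation. Put $\lambda=\frac94\beta^2$, so that $\varpi=\eta-\lambda\alpha$ and $\lambda'=O(|\eta|^2)$. With the summation convention, Hamilton's equation is
$$
\varpi_i'=-\varpi_k\,\partial_i\mathcal X^k-w^{-2}(\partial_ia^{kl})\varpi_k\varpi_l .
$$
Differentiating $a^{kl}\alpha_l=0$ gives $(\partial_ia^{kl})\alpha_l=-a^{kl}\partial_i\alpha_l$ and $(\partial_ia^{kl})\alpha_k\alpha_l=0$. Hence
$$
w^{-2}(\partial_ia^{kl})\varpi_k\varpi_l=\lambda W^l\partial_i\alpha_l+O(|\eta|^2).
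$$
Adding $(\lambda\alpha_i)'=\lambda(\mathcal X^l+W^l)\partial_l\alpha_i+O(|\eta|^2)$ to $\varpi_i'$, we obtain
$$
\eta_i'=-\eta_k\partial_i\mathcal X^k+\lambda\big(\alpha_k\partial_i\mathcal X^k+\mathcal X^l\partial_l\alpha_i\big)+\lambda W^l(\partial_l\alpha_i-\partial_i\alpha_l)+O(|\eta|^2).
$$
The first bracket is $(\mathrm{Lie}_{\mathcal X}\alpha)_i=0$.
\end{proof}

\subsection{Straight characteristics and their variations}\label{se.straight}

Let $\sigma$ be a chord and let $\beta\ne0$ be small. Lemma~\ref{le.hamil} provides the null bicharacteristic
\begin{equation}\label{eq.straight}
\eta=0,\qquad\beta\text{ constant},\qquad\xi(s)=\dot\sigma(s),\qquad w(s)=1+\tfrac92\beta(s-\ell),
\end{equation}
which we call \emph{straight}. We have
\begin{equation}\label{eq.z}
w(s)=\tfrac92\beta\,(s-z)\qquad\text{with}\qquad z=\ell-\frac2{9\beta},
\end{equation}
and all the large real values of $z$ are obtained in this way.

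For $\zeta^+\in T_{\xi^+}\partial S^+$ and small $t$, consider the null bicharacteristic which ends over $\xi^+$, at $s=\ell$, with the boundary covector
\begin{equation}\label{eq.var}
\mu^+_t=\beta\,dw-\tfrac94\beta^2\alpha+t\,\mathbf i_{\zeta^+}d\alpha .
\end{equation}
For $t=0$ it is \eqref{eq.straight}. Since $\eta$ vanishes identically when $t=0$, the derivative $\dot\eta=\partial_t\eta|_{t=0}$ is a well-defined covector field along $\dot\sigma$. The variations of $\xi$, $w$, $\beta$ and of the entrance time do not enter its equation or its boundary values.

By Lemma~\ref{le.hamil}, $\dot\eta(\mathcal X)=0$. So $\dot\eta=\mathbf i_\zeta d\alpha$ for a unique section $\zeta=(j,k)$ of $\ker\alpha$. Then $a\dot\eta=(0,-j)$ and
\begin{equation}\label{eq.W}
\dot W:=\partial_tW|_{t=0}=(0,\,-2w^{-2}j).
\end{equation}
The last equation of Lemma~\ref{le.hamil} gives $\mathrm{Lie}_{\mathcal X}\dot\eta=\frac94\beta^2\,\mathbf i_{\dot W}d\alpha$. Since $d\alpha$ is invariant under the flow, this means $\mathrm{Lie}_{\mathcal X}\zeta=\frac94\beta^2\dot W$. With \eqref{eq.lie} and \eqref{eq.z} we get
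$$
k=j',\qquad j''+Rj=-\frac{9\beta^2}{2w^2}\,j=-\frac{2}{9(s-z)^2}\,j .
$$
This is equation \eqref{eq.model}.

Let $I^\pm:T_{\xi^\pm}\partial S^\pm\to\rz^{2d-2}$ be the projection onto $\ker\alpha$ along $\mathcal X$, read in the parallel frame. It is an isomorphism, because $\mathcal X$ is transversal to $\partial S^\pm$, and it preserves $d\alpha$. It depends on the second fundamental form of $\partial Q$, but not on $\beta$. The restriction of $\dot\eta(0)$ to $T_{\xi^-}\partial S^-$ can be written $\mathbf i_{\zeta^-}d\alpha$ with $\zeta^-\in T_{\xi^-}\partial S^-$. Then $(j,j')$ equals $I^-\zeta^-$ at $s=0$ and $I^+\zeta^+$ at $s=\ell$, so that
\begin{equation}\label{eq.transfer}
\zeta^+=(I^+)^{-1}\,T_R(\ell,z)\,I^-\,\zeta^- .
\end{equation}
In particular, every real solution $j$ to \eqref{eq.model} arises from some $\zeta^+$.

\subsection{Proof of Theorem~\ref{th.chord}}

The final vectors agree by Proposition~\ref{pr.compare}-a). The covectors \eqref{eq.var} are defined in terms of the boundary only, and they are small when $\beta$ and $t$ are small. By Proposition~\ref{pr.compare}-c), the corresponding bicharacteristics of the two manifolds start from the same point of $T^*\partial X^-$.

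For $t=0$, the initial values of $w$ are $1-\frac92\beta\ell_i$. Hence $\ell_1=\ell_2=\ell$, and the parameter $z$ is the same for both manifolds.

The restriction of $\eta$ to $T\partial S^-$ is determined by the initial point in $T^*\partial X^-$. So $\zeta^-$ is the same for both manifolds, whatever $\zeta^+$ is. Then \eqref{eq.transfer} gives, for all large real $z$,
$$
T_{R_1}(\ell,z)\,N^-=N^+\,T_{R_2}(\ell,z),\qquad N^\pm=I_1^\pm(I_2^\pm)^{-1}.
$$
The frames coincide at $s=0$, so $I_1^-$ and $I_2^-$ agree on vertical vectors. This means $N^-(0,y)=(0,y)$. Proposition~\ref{pr.nonlin} yields $R_1=R_2$ and $I_1^-=I_2^-$.

Finally, the Jacobi field induced by $\zeta\in T_{\xi^-}\partial S^-$ is $\alpha(\zeta)\dot\sigma_i+y_i$, where $y_i''+R_iy_i=0$ and $(y_i,y_i')(0)=I_i^-\zeta$. Its components do not depend on $i$.\qed

\section{Global result}\label{se.global}

In this section the assumptions of Theorem~\ref{th.main} are in force. The set
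$$
\mathcal D=\{(\xi,s):\ \xi\in\mathcal W,\ 0<s<\ell_1(\xi)\}
$$
is open, and $(\xi,s)\mapsto\varphi_1^s\xi$ is a diffeomorphism from $\mathcal D$ onto an open set $\mathcal U\subset SQ_1$. The points of $\mathcal D$ with $\xi\in\mathcal W'$ are dense in $\mathcal D$.

Let $r(q)$ be the distance from $q\in Q_1$ to the boundary. Let $\mathcal N_q$ be the set of final unit vectors of the shortest paths from $\partial Q$ to $q$. It is nonempty and compact, and $\mathcal N=\bigcup_q\mathcal N_q$ is closed in $SQ_1$. Shortest paths leave the boundary normally and do not meet it again. Therefore $\mathcal N\subset\mathcal U$. In particular, $\mathcal U$ meets every fiber of $SQ_1$ in a nonempty open set.

\subsection{Gluing across the cut locus}

Let $\mathcal F$ be either the sheaf of local isometries from $Q_1$ to $Q_2$, or the sheaf of parallel sections of a vector bundle with connection over $Q_1$. In both cases, two sections over a connected open set coincide as soon as they have the same germ at one point.

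\begin{lemma}\label{le.glue}
Assume that a germ $\Psi_\theta$ of $\mathcal F$ at $\pi\theta$ is given for every $\theta\in\mathcal U$, and that:
\begin{description}
\item[i)] every point of $\mathcal U$ has an open neighborhood $\mathcal U'\subset\mathcal U$ such that the germs $\Psi_\theta$, $\theta\in\mathcal U'$, come from a single section over $\pi(\mathcal U')$;
\item[ii)] $\Psi_{-\theta}=\Psi_\theta$ whenever $\theta$ and $-\theta$ both belong to $\mathcal U$.
\end{description}
Then $\mathcal F$ has a section over $Q_1$ whose germ at $\pi\theta$ is $\Psi_\theta$ for every $\theta\in\mathcal N$.
\end{lemma}

\begin{proof}
Call a point $q$ good when $\Psi_\theta$ does not depend on $\theta\in\mathcal N_q$. Points close to the boundary are good, because $\mathcal N_q$ then has a single element.

\noindent\textbf{a)} Let $q$ be good, and cover $\mathcal N_q$ by finitely many sets $\mathcal U'$ as in i), each meeting $\mathcal N_q$. The corresponding sections coincide near $q$. Since $\mathcal N$ is closed, these sets also cover $\mathcal N_{q'}$ for $q'$ close to $q$. Hence the good points form an open set, on which the germs define a section $\Psi$.

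\noindent\textbf{b)} Suppose that some points are not good. They form a compact subset of $Q_1$. Let $q$ minimize $r$ on this set, so that $\Psi$ is defined on $\{r<r(q)\}$. Take $\theta,\theta'\in\mathcal N_q$. We show that $\Psi_\theta=\Psi_{\theta'}$, which is a contradiction. If $\theta'=-\theta$, this is ii).

Otherwise, represent both germs by sections on a small ball $B$ centered at $q$. For small $t>0$ the vector $\varphi_1^{-t}\theta$ belongs to $\mathcal N$. So by i), $\Psi_\theta=\Psi$ near $\exp_q(-t\theta)$. Similarly $\Psi_{\theta'}=\Psi$ near $\exp_q(-t\theta')$. For $y$ in the segment $[\theta,\theta']$ of $T_qQ_1$ we have
$$
y\cdot\theta+y\cdot\theta'=1+\theta\cdot\theta'>0 .
$$
The first variation formula, applied to each of the two shortest paths, gives
$$
r(\exp_q(-ty))\le r(q)-t\max(y\cdot\theta,\,y\cdot\theta')+O(t^2)<r(q)
$$
for small $t>0$, uniformly in $y$. Hence $\exp_q(-t\theta)$ and $\exp_q(-t\theta')$ lie in the same connected component of $B\cap\{r<r(q)\}$. On this component $\Psi_\theta=\Psi=\Psi_{\theta'}$. Therefore $\Psi_\theta=\Psi_{\theta'}$ on $B$.
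\end{proof}

\subsection{The manifold and the metric}

Define $e_i(\xi,s)=\pi\varphi_i^s\xi$ on $\mathcal D$. The map $e_2$ takes its values a priori in the closed extension of $Q_2$. Both maps are submersions, because the geodesic flow is transversal to $\partial S^-$.

The differential of $e_i$ is given by $\dot\sigma_i$ and by the Jacobi fields of Theorem~\ref{th.chord}. When $\xi\in\mathcal W'$, that theorem shows that at $(\xi,s)$
\begin{equation}\label{eq.pull}
e_1^*g_1=e_2^*g_2\qquad\text{and}\qquad e_2(\xi,s)\in\overline Q_2 .
\end{equation}
By density, \eqref{eq.pull} holds on all of $\mathcal D$. Since $e_2$ is an open map, $e_2(\mathcal D)\subset Q_2$.

By \eqref{eq.pull}, $de_1$ and $de_2$ have the same kernel. Hence, near any point $(\xi,s)$, we can write $e_2=\Psi_\theta\circ e_1$ for a unique germ $\Psi_\theta$ at $\pi\theta$, where $\theta=\varphi_1^s\xi$. By \eqref{eq.pull} again, $\Psi_\theta$ is a local isometry. Condition i) of Lemma~\ref{le.glue} holds by construction.

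Let us check ii). Assume $\pm\theta\in\mathcal U$. The vectors $\theta'=\varphi_1^s\xi$ with $\xi\in\mathcal W'$ are dense near $\theta$. For such a vector, let $\ell$ and $\xi^+$ be the common length and final vector of the two chords. Then
$$
-\theta'=\varphi_1^{\ell-s}(-\xi^+)\qquad\text{and}\qquad e_2(-\xi^+,\ell-s)=e_2(\xi,s).
$$
So $\Psi_{-\theta}$ and $\Psi_\theta$ agree at $\pi\theta'$, and by density they agree near $\pi\theta$.

Lemma~\ref{le.glue} now provides a local isometry $\Psi:Q_1\to Q_2$. Near the boundary it is the identity in boundary normal coordinates, so it extends smoothly to $\overline Q_1$. Exchanging the indices gives a local isometry $\Psi':Q_2\to Q_1$. The maps $\Psi'\circ\Psi$ and $\Psi\circ\Psi'$ are local isometries of connected manifolds and they are the identity near the boundary. Hence they are the identity everywhere, and $\Psi$ is an isometry.

From now on we identify $(\overline Q_1,g_1)$ and $(\overline Q_2,g_2)$ by means of $\Psi$. This does not change the albedo operators.

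\subsection{The force}

We shall use twice the following remark. Let $k$ be continuous on $[0,\ell]$, let $\kappa>0$, and let $w$ be given by \eqref{eq.straight}. Then
\begin{equation}\label{eq.moments}
\Big(\int_0^\ell k(s)\,w(s)^{-\kappa}\,ds=0\ \text{ for all small }\beta\neq0\Big)\ \Longrightarrow\ k=0 .
\end{equation}
Indeed, the Taylor coefficients in $\beta$ are nonzero multiples of the moments of $k$.

Take a chord $\sigma$ issued from $\mathcal W'$ and a small $\beta\neq0$. Choose $\phi$ satisfying \eqref{eq.small} with $d\phi(\xi^+)=\mu_0^+$, as in \eqref{eq.var}. The functions $\Phi_0$ and $\Phi_1$ depend only on $g$ and $\phi$. So \eqref{eq.phase} gives
$$
Z\big(\Phi_2^{(1)}-\Phi_2^{(2)}\big)=-(F_1-F_2)\cdot\nabla_v\Phi_0 .
$$
By Proposition~\ref{pr.compare}-b), the difference $\Phi_2^{(1)}-\Phi_2^{(2)}$ vanishes at both ends of the straight characteristic. Along it, $\nabla_v\Phi_0=\frac32\beta\rho^{1/2}\dot\sigma$ and $Z=\rho\frac d{ds}$. We obtain
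$$
\int_0^\ell(F_1-F_2)(\sigma(s))\cdot\dot\sigma(s)\ w(s)^{-1/3}\,ds=0 .
$$
By \eqref{eq.moments} and density, $(F_1-F_2)\cdot\theta=0$ for all $\theta\in\mathcal U$. Since $\mathcal U$ meets every fiber in a nonempty open set, $F_1=F_2$.

\subsection{The connection}

The second part of Proposition~\ref{pr.compare}-b) now applies. The equality of the amplitudes $b_0$ means that $\nabla^1$ and $\nabla^2$ have the same parallel transport from one end of a characteristic to the other. This includes the chords themselves, which correspond to $\phi=0$.

For $\theta=\varphi^s\xi\in\mathcal U$, let $\Pi^i(\theta)$ be the parallel transport of $\nabla^i$ along the geodesic from $\pi\xi$ to $\pi\theta$. Set
$$
G(\theta)=\Pi^2(\theta)\,\Pi^1(\theta)^{-1}.
$$
This is a unitary section of $\pi^*\mathrm{Hom}(E_1,E_2)$, and $\nabla_{\mathcal X}G=0$ for the induced connection. Around a chord $\sigma$ issued from $\mathcal W'$, it is smooth up to the boundary and equal to $\Id$ on both $\partial S^-$ and $\partial S^+$. We claim that its vertical derivatives vanish along $\dot\sigma$.

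Consider the characteristic $\xi(s)$ given by \eqref{eq.var}. For $i=1,2$, let $u_i$ be a $\nabla^i$-parallel section along it, with a final value independent of $t$ and $\beta$. The two parallel transports from end to end are equal and unitary. So $\langle u_2,Gu_1\rangle$ has the same value at both ends. Since $\xi'=\mathcal X+W$, this gives
$$
\int\langle u_2,(\nabla_WG)u_1\rangle\,ds=0 .
$$
Differentiate at $t=0$, where $W=0$. By \eqref{eq.W} and \eqref{eq.z} we get
$$
\int_0^\ell(s-z)^{-2}\,k(s)\cdot j(s)\,ds=0,
\qquad\text{where}\quad k(s)\cdot y=\langle u_2,(\nabla_{(0,y)}G)u_1\rangle
$$
for real $y$, the last expression being evaluated at $\dot\sigma(s)$. The function $k$ does not depend on $z$, and $j$ is an arbitrary solution to \eqref{eq.model}. Proposition~\ref{pr.lin} gives $k=0$. The final values of $u_1$ and $u_2$ are arbitrary, so the claim follows.

By density, the vertical derivatives of $G$ vanish on all of $\mathcal U$. Hence, near each $\theta\in\mathcal U$, $G$ is the pull-back of a local section $G_\theta$ of $\mathrm{Hom}(E_1,E_2)$. The equation $\nabla_{\mathcal X}G=0$ says that $\nabla G_\theta$ vanishes on an open set of directions at each point. So $G_\theta$ is parallel.

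On a chord issued from $\mathcal W'$, $G$ equals $\Id$ at both ends. Therefore $G(-\theta)=G(\theta)$ there when $\pm\theta\in\mathcal U$, and condition ii) follows by density. Lemma~\ref{le.glue} gives a parallel unitary section $G$ of $\mathrm{Hom}(E_1,E_2)$ over $Q$. Near the boundary it is given by parallel transport along the normal geodesics. It thus extends smoothly to $\overline Q$, with the value $\Id$ on $\partial Q$. We use it to identify the two bundles and their connections.

\subsection{The potential}

At this stage the phases and the amplitude $b_0$ are the same in the whole flow box. By \eqref{eq.ampl},
$$
\nabla_Z\big(b_1^{(1)}-b_1^{(2)}\big)=(c_1-c_2)\,b_0 .
$$
By Proposition~\ref{pr.compare}-b), the difference $b_1^{(1)}-b_1^{(2)}$ vanishes at both ends of a straight characteristic. Write $c_i$ as a matrix in a parallel frame of $E$ along $\sigma$. Since $b$ is arbitrary and $\rho=w^{2/3}$, we obtain
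$$
\int_0^\ell(c_1-c_2)(\sigma(s))\,w(s)^{-2/3}\,ds=0 .
$$
By \eqref{eq.moments}, $c_1=c_2$ along every chord issued from $\mathcal W'$. These chords are dense in $\overline Q$, so $c_1=c_2$. This ends the proof of Theorem~\ref{th.main}.\qed

\section{Applications}\label{se.appli}

\subsection{Closed manifolds observed from a small ball}

\begin{corollary}
For $i=1,2$, consider the Langevin process with force $-\nabla V_i$, $V_i$ smooth, on a closed connected riemannian manifold $M_i$ of dimension $d\ge2$. The friction and the temperature are the same for both. Let $B_i\subset M_i$ be small closed geodesic balls, identified by an isometry. Assume that, for almost every state in which a particle leaves the ball, the law of its state at the first return is the same in $M_1$ and $M_2$. Then the isometry of the balls extends to an isometry $\Psi:M_1\to M_2$, and $V_1-V_2\circ\Psi$ is constant outside $B_1$.
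\end{corollary}

\begin{proof}
Apply Theorem~\ref{th.main} to the connected manifolds $Q_i=M_i\setminus B_i$, in the scalar case with $c_i=0$. The resulting isometry and the given one are both the identity in normal coordinates along $\partial B_1$. They therefore fit together smoothly.
\end{proof}

The return times need not be recorded, and the ball may be arbitrarily small.

\subsection{Comments}

\begin{itemize}
\item Theorem~\ref{th.main} distinguishes manifolds which both limiting problems confuse. Examples are conformal surfaces with the same Dirichlet-to-Neumann map, and the lens equivalent manifolds of \cite{CrKl}.
\item The behaviour of the process outside a flow box enters Proposition~\ref{pr.wkb} only through the bound $\|M_\tau\|\le1$. Hence Theorem~\ref{th.chord} needs only the test functions $f$ supported in a conic neighborhood of the two final vectors.
\item The friction and the temperature have been assumed constant and known. For a variable diffusion coefficient, \eqref{eq.straight} is in general no longer a bicharacteristic. We do not treat this case, nor the global problem with data on a proper open subset of $\partial Q$. No stability estimate is claimed: the proof uses exponentially rare events and an analytic continuation.
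\end{itemize}

\end{document}
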